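# The Erdenberger–Grushevsky–Hulek conjecture and the well-rounded retract

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a toroidal compactification of any Hermitian locally symmetric variety, every product of boundary divisors pushes forward to a linear combination of Baily–Borel strata. This proves the vanishing conjecture of Erdenberger, Grushevsky and Hulek. We then answer a question of Shepherd-Barron by computing all top intersection numbers of divisors on the perfect cone compactification of $\mathcal A_g$. The nonzero ones are integrals of powers of the determinant over the space of well-rounded lattices.

## 1. Introduction

We work over $\mathbb C$, and Chow groups have rational coefficients. Put $t_k=k(k+1)/2$. For $g\ge2$, the rational Picard group of the perfect cone compactification $\mathcal A_g^{\rm Perf}$ is spanned by the Hodge class $L$ and the boundary $D$. Shepherd-Barron [SB, p. 41] asked for the numbers
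$$a_N^{(g)}=\int_{\mathcal A_g^{\rm Perf}}L^{t_g-N}D^N,$$
which we compute on the stack. Hirzebruch–Mumford proportionality [M] gives
$$a_0^{(k)}=2^{-k}\,t_k!\prod_{i=1}^k\frac{|\zeta(1-2i)|}{(2i-1)!!}\qquad(k\ge0).$$

**Previous results.** All $a_N^{(g)}$ are known for $g\le3$ by van der Geer [vdG], and for $g=4$ by Erdenberger, Grushevsky and Hulek [EGH1]. In [EGH2] the latter authors computed $a_N^{(g)}$ for all $g$ and $N<3g-3$, the range in which only torus ranks at most two matter. They made the following conjecture.

**Conjecture** [EGH2, Conjecture 1.2]. *The number $a_N^{(g)}$ vanishes unless $t_g-N=t_k$ for some $k\le g$.*

They also asked whether this holds for other toroidal compactifications and for other arithmetic quotients. Recently Bae, Feusi, Iribar López and Molcho [BFIM] determined the tautological ring of the universal family in torus rank at most one. To my knowledge, the conjecture and Shepherd-Barron's question were open for $g\ge5$ and $N\ge3g-3$.

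**New results.** Let $\mathbb D$ be a bounded symmetric domain of dimension $d$, and let $\Gamma_0$ be an arithmetic group acting on it. Let $Y$ be the Baily–Borel compactification of $\Gamma_0\backslash\mathbb D$. For a rational boundary component $F$, including $F=\mathbb D$, let $Y_F\subset Y$ be the closure of its image.

**Theorem A.** *Let $\pi:X\to Y$ be any toroidal compactification, and let $D_1,\dots,D_N$ be $\mathbb Q$-Cartier divisors supported on its boundary, not necessarily distinct. Then*
$$\pi_*(D_1\cdots D_N)\in\sum_{\dim F=d-N}\mathbb Q\,[Y_F]\ \subset\ \mathrm{CH}_{d-N}(Y).$$
*In particular, this class vanishes if $Y$ has no stratum of dimension $d-N$.*

The class $L$ is pulled back from the Satake compactification, whose strata have dimensions $t_k$. So Theorem A proves the conjecture, together with both extensions proposed in [EGH2].

To state the remaining numbers, write $T[v]=v^tTv$ and consider the Ryshkov polyhedron
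$$R=\{T\in\mathrm{Sym}_r(\mathbb R): T[v]\ge1\text{ for all }v\in\mathbb Z^r\setminus0\}.$$
A *frame* is a set $V=\{\pm v_1,\dots,\pm v_r\}$, where the $v_i\in\mathbb Z^r$ are primitive and linearly independent. We also write $V$ for the matrix with columns $v_i$. Put
$$K_V=\{V^tTV:\ T\in R,\ T[v_1]=\dots=T[v_r]=1\}.$$
This is a compact rational polytope of symmetric matrices $S$ with unit diagonal. It is nonempty for only finitely many $\mathrm{GL}_r(\mathbb Z)$-orbits of frames. The $K_V$ of dimension $\binom r2$ are the top-dimensional cells of the well-rounded retract [A]. Define the rational number
$$M_r(k)=\sum_{V\bmod \mathrm{GL}_r(\mathbb Z)}\frac{|\det V|^{-(2k+r+1)}}{|\mathrm{Aut}\,V|}\int_{K_V}(\det S)^{k+1}\prod_{i<j}dS_{ij},$$
where $\mathrm{Aut}\,V$ is the stabilizer of $V$ in $\mathrm{GL}_r(\mathbb Z)$.

**Theorem B.** *Let $g=k+r\ge2$ with $k\ge0$ and $r\ge1$, and let $N=t_g-t_k$. Then*
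$$a_N^{(g)}=(-1)^{N-r}\,2^N N!\,\frac{(2k+1)!}{(2k+r+1)!}\;M_r(k)\;a_0^{(k)}.$$

For the standard frame, $K_V$ contains the identity matrix in its interior, so $M_r(k)>0$. Thus $a_N^{(g)}\neq0$ **if and only if** $t_g-N$ is a triangular number. Theorem 7 below extends Theorem B to all boundary classes on all toroidal compactifications of $\mathcal A_g$. Section 6 treats arbitrary $\lambda$-classes and gives examples.

**Method.** We adapt the strategy of Johnston [J, §3], who pushes forward piecewise polynomial classes in logarithmic Gromov–Witten theory one stratum at a time. He replaces a function on the star of a cone by a preferred extension, computes the resulting term by toric localization, and passes the error to deeper strata.

Here, in place of a preferred extension, we compare a function with its translate under a dilation attached to the cusp. This is a weight argument in the tradition of Beauville and Deninger–Murre; a related one is combined with Brion's formula in [BFIM]. For Theorem B we remove the contributions of the shallower cusps using the Cayley identity, a device familiar from Maass's and Shintani's work on zeta functions of quadratic forms.

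## 2. Piecewise polynomials and toroidal compactifications

Let $\mathbf G$ be the connected semisimple $\mathbb Q$-group defining $\Gamma_0$, and put $G=\mathbf G(\mathbb Q)\cap\mathbf G(\mathbb R)^\circ\supset\Gamma_0$. We use the following standard facts from [AMRT, Ch. III–IV].

**Cusps.** The normalizer $Q_F$ of $F$ is a rational parabolic subgroup. Let $W_F$ be its unipotent radical and $U_F$ the centre of $W_F$. Then
$$2(d-\dim F)=2\dim U_F+\dim(W_F/U_F).\tag{1}$$
A rational Levi subgroup of $Q_F$ has a central cocharacter, defined over $\mathbb Q$ in the adjoint group, with weight $1$ on $W_F/U_F$ and weight $2$ on $U_F$. Lifting a multiple of it to $\mathbf G$ gives an integer $n\ge2$ and an element $\delta_F\in G\cap Q_F$ such that:

- $\delta_F$ is central modulo $W_F$ and fixes $F$ pointwise;
- conjugation by $\delta_F$ acts as $n$ on $W_F/U_F$ and as $n^2$ on $U_F$.

For a group $\Gamma\subset\Gamma_0$, let $\Gamma_F=\Gamma\cap Q_F$. Let $\Gamma^F\subset\Gamma_F$ be the subgroup acting trivially on $U_F$.

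**Cones.** There is an open cone $C_F\subset U_F(\mathbb R)$. Its rational closure $C_F^*$ is the union of the $C_{F'}$ with $F\subset\overline{F'}$. The group $G$ acts on $\Delta=\bigsqcup_F C_F$.

A $\Gamma$-admissible fan $\Sigma$ is a $\Gamma$-invariant decomposition of $\Delta$ into rational polyhedral cones, with finitely many orbits. It defines a compactification $X_{\Gamma,\Sigma}$ and a map $\pi:X_{\Gamma,\Sigma}\to Y$. Strata correspond to orbits of cones. If the relative interior $\sigma^\circ$ lies in $C_F$, then the stratum of $\sigma$ lies over the image of $F$. These constructions are functorial for refinement, change of level and conjugation by $G$.

**Good models.** Call $(\Gamma,\Sigma)$ *good* if $\Gamma$ is neat and of finite index in $\Gamma_0$, the fan $\Sigma$ is smooth and projective, and $\Sigma/\Gamma$ is the cone over a simplicial complex. After shrinking the group, any finite set of admissible fans has a common good refinement. The last condition is achieved by barycentric subdivision.

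On a good model, the stabilizer of a cone $\sigma$ with $\sigma^\circ\subset C_F$ is $\Gamma^F$. Indeed, its image in $\mathrm{Aut}(C_F)$ is finite, hence trivial by neatness.

**Piecewise polynomials.** Let $\mathcal P^N$ be the space of functions on $\Delta$ that, for some good model, are $\Gamma$-invariant and restrict to a homogeneous rational polynomial of degree $N$ on each cone. The group $G$ acts on $\mathcal P^N$ by $(af)(x)=f(a^{-1}x)$. Put
$$\mathcal P^N_e=\{f\in\mathcal P^N: f|_{C_F}=0\text{ whenever }\dim F>e\}.$$

Fix a good model. For a ray $\rho$, let $x_\rho$ be the piecewise linear function equal to $1$ at the primitive generator of $\rho$ and to $0$ on all other rays. The invariant piecewise polynomials form the Stanley–Reisner ring of $\Sigma/\Gamma$. Sending the orbit sum of $x_\rho$ to the boundary divisor $D_\rho$ defines a ring homomorphism $f\mapsto[f]$ to $\mathrm{CH}^*(X_{\Gamma,\Sigma})$. It commutes with pullback between good models, since it does so in degree one. By the projection formula,
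$$I(f)=\frac{1}{[\Gamma_0:\Gamma]}\,\pi_*[f]\in\mathrm{CH}_{d-N}(Y)$$
is independent of the model.

Suppose $\sigma^\circ\subset C_F$, and let $m=\prod_{\rho\subset\sigma}x_\rho^{c_\rho}$ with all $c_\rho\ge1$. We call
$$f=\sum_{\gamma\in\Gamma/\Gamma^F}\gamma m$$
an *elementary function of type $F$*. The monomial $m$ is supported on the $C_{F'}$ with $F'\subset\overline F$, so $f\in\mathcal P^N_{\dim F}$. The class $[f]=\prod D_\rho^{c_\rho}$ is supported on the closure $Z_\sigma$ of the stratum of $\sigma$.

The cones with interior in some $C_F$ with $\dim F>e$ form a subcomplex. Hence every element of $\mathcal P_e^N$ is a linear combination of elementary functions of types $F$ with $\dim F\le e$.

Let $\bar f$ denote the average of the $\Gamma_0$-translates of $f$. For $f$ elementary as above, $\gamma m$ vanishes on $C_F$ unless $\gamma F=F$. Therefore
$$\bar f|_{C_F}=\frac{[\Gamma_0^F:\Gamma^F]}{[\Gamma_0:\Gamma]}\sum_{\gamma\in\Gamma_{0,F}/\Gamma_0^F}\gamma\,(m|_{C_F}).\tag{2}$$

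Finally, if $a\in G$ and both $\Gamma$ and $a\Gamma a^{-1}$ lie in $\Gamma_0$, then they have the same index, because they have the same covolume.

## 3. Proof of Theorem A

Fix representatives $F$ of the finitely many $\Gamma_0$-orbits of rational boundary components, and fix an element $\delta_F$ for each. Let $\mathcal R\subset\mathcal P^N$ be the span of the following elements:

1. $\gamma f-f$, for $\gamma\in\Gamma_0$ and $f\in\mathcal P^N$;
2. $\delta_Ff-f$, where $F$ is a representative and $f$ is elementary of type $F$ on a good model with $\delta_F\Gamma\delta_F^{-1}\subset\Gamma_0$.

**Lemma 1.** *$I(\mathcal R)=0$.*

*Proof.* Let $a=\gamma$ or $a=\delta_F$. It induces an isomorphism $X_{\Gamma,\Sigma}\to X_{a\Gamma a^{-1},a\Sigma}$ carrying $[f]$ to $[af]$, and the two groups have the same index in $\Gamma_0$.

If $a\in\Gamma_0$, this isomorphism commutes with the maps to $Y$. If $a=\delta_F$, it commutes with them on the stratum of $\sigma$, because $\delta_F$ fixes $F$ pointwise. It therefore does so on the closure $Z_\sigma$, which supports $[f]$. In both cases $I(af)=I(f)$. ∎

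**Lemma 2.** *$\mathcal P^N=\mathcal P^N_{d-N}+\mathcal R$.*

*Proof.* It suffices to show that $\mathcal P_e^N\subset\mathcal P^N_{e-1}+\mathcal R$ for $e>d-N$.

Given $f\in\mathcal P_e^N$, choose a good model for it with $\Gamma$ normal in $\Gamma_0$ and with $\delta_F\Gamma\delta_F^{-1}\subset\Gamma_0$ for every representative $F$. By linearity and the relations of the first kind, we may assume that $f$ is elementary of type $F$, where $F$ is a representative of dimension $e$.

Put $\delta=\delta_F$ and $\Gamma'=\delta\Gamma\delta^{-1}$. Then $\delta f$ is elementary of type $F$ on $(\Gamma',\delta\Sigma)$, with monomial $\delta m$. We compare the right sides of (2) for $f$ and $\delta f$.

First, $[\Gamma_0:\Gamma']=[\Gamma_0:\Gamma]$. Second, $\delta$ acts on $C_F$ as the scalar $n^2$, so
$$(\delta m)|_{C_F}=n^{-2N}m|_{C_F}.$$
Third, $\Gamma^F$ and $\Gamma'^F=\delta\Gamma^F\delta^{-1}$ have the same image in $Q_F/W_F$. Their intersections with $W_F$ are lattices in $W_F(\mathbb R)$. By (1), conjugation by $\delta$ multiplies covolumes in $W_F(\mathbb R)$ by $n^{2(d-e)}$. Hence
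$$[\Gamma_0^F:\Gamma'^F]=n^{2(d-e)}[\Gamma_0^F:\Gamma^F].$$

It follows that the $\Gamma_0$-invariant function
$$u=\overline{\delta f}-n^{2(d-e-N)}\bar f$$
vanishes on $C_F$, and so on all its $\Gamma_0$-translates. Both terms vanish on every other $C_{F'}$ with $\dim F'\ge e$. Thus $u\in\mathcal P^N_{e-1}$.

Modulo $\mathcal R$ we have $u\equiv(1-n^{2(d-e-N)})f$. The coefficient is nonzero because $e\ne d-N$. ∎

*Proof of Theorem A.* By Lemmas 1 and 2, $I(\mathcal P^N)=I(\mathcal P^N_{d-N})$. A class in the latter space is represented by a $(d-N)$-cycle on $\bigcup_{\dim F\le d-N}Y_F$. It is therefore a combination of the $[Y_F]$ with $\dim F=d-N$.

Now pull $D_1,\dots,D_N$ back to a good model dominating $X$. There they are the classes of piecewise linear functions $\psi_1,\dots,\psi_N$. The class $\pi_*(D_1\cdots D_N)$ is a rational multiple of $I(\psi_1\cdots\psi_N)$. ∎

## 4. A functional on the cone of quadratic forms

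Fix $r\ge1$ and $k\ge0$, and put
$$s=t_r,\qquad N=s+kr,\qquad w=2k+r+1,\qquad b=\frac{(2k+r+1)!}{(2k+1)!}.$$
Note that $N=t_{k+r}-t_k$.

Let $U=\mathrm{Sym}_r(\mathbb R)$, with lattice $\mathrm{Sym}_r(\mathbb Z)$. An element $h\in\mathrm{GL}_r(\mathbb Q)$ acts by $x\mapsto hxh^t$. We write linear forms on $U$ as $\langle T,x\rangle=\mathrm{tr}(Tx)$, so the dual lattice consists of the half-integral symmetric matrices. Let $C\subset U$ be the positive definite cone and $C^*$ its rational closure.

### 4.1. Localization

For a simplicial cone $\tau=\{l_1,\dots,l_s\ge0\}$, put
$$e_\tau=\frac{|\det(l_1,\dots,l_s)|}{l_1\cdots l_s},$$
where the determinant is taken with respect to the lattice. We use two results of Brion.

**(B1)** [B2] Let $f$ be a continuous piecewise polynomial on a complete simplicial fan. Then $\beta(f)=\sum_{\tau\text{ maximal}}f|_\tau\,e_\tau$ is a polynomial, and it is unchanged by refinement. For a smooth fan, $\beta$ is the equivariant pushforward from the toric variety to a point.

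**(B2)** [B1] Let $K$ be a rational polytope in a $p$-dimensional space. Take a complete simplicial fan in the dual space such that, for each maximal cone $\tau$, some point $S_\tau\in K$ minimizes every $x\in\tau$ on $K$. Then, for the lattice measure,
$$\sum_\tau e^{\langle S_\tau,x\rangle}e_\tau(x)=(-1)^p\int_Ke^{\langle S,x\rangle}dS.$$
If $\dim K<p$, both sides vanish, since the $e_\tau$ sum to zero over a subdivision of a cone containing a line.

Let $\Omega$ be the constant coefficient differential operator with $\Omega e^{\langle T,x\rangle}=\det(2T)e^{\langle T,x\rangle}$. For $f$ homogeneous of degree $s+kr$ on a complete fan in $U$, define the number
$$\langle f\rangle_k=(-1)^{kr}\,\Omega^k\beta(f).$$

**Lemma 3.** *For $h\in\mathrm{GL}_r(\mathbb Q)$,*
$$\langle hf\rangle_k=|\det h|^{-w}\langle f\rangle_k,\qquad \langle\det\cdot f\rangle_{k+1}=(-1)^r\,b\,\langle f\rangle_k.$$

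*Proof.* The determinant of $h$ on $U$ is $(\det h)^{r+1}$, so $\beta(hf)=|\det h|^{-r-1}h\beta(f)$. Also $\Omega\circ h=(\det h)^{-2}\,h\circ\Omega$, as one checks on exponentials. This proves the first identity.

For the second, put $P=\beta(f)$, so that $\beta(\det\cdot f)=\det\cdot P$. For a polynomial $A$ on $U$, let $A(\partial_T)$ be the operator in $T$ that multiplies $e^{\langle T,x\rangle}$ by $A(x)$. If $A$ is homogeneous of degree $ir$, then $\Omega^iA=A(\partial_T)\det(2T)^i$.

The Cayley identity for symmetric matrices [Gå] states that
$$\det(\partial_T)(\det T)^z=z\,(z+\tfrac12)\cdots(z+\tfrac{r-1}2)\,(\det T)^{z-1}.$$
Hence $\det(\partial_T)\det(2T)^{k+1}=b\det(2T)^k$. Therefore
$$\Omega^{k+1}(\det\cdot P)=P(\partial_T)\det(\partial_T)\det(2T)^{k+1}=b\,\Omega^kP.\qquad∎$$

### 4.2. Periodic functions

Call a function on $C^*$ *periodic* if, for some finite-index subgroup $H\subset\mathrm{GL}_r(\mathbb Z)$, it is $H$-invariant and piecewise polynomial on an $H$-admissible fan. Call it *cuspidal* if it also vanishes on $C^*\setminus C$.

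On a simplicial admissible fan, consider a monomial $\prod_{\rho\subset\sigma}x_\rho^{c_\rho}$ with all $c_\rho\geq1$. Call it *interior* if $\sigma^\circ\subset C$. The star of such a cone is finite and is a neighbourhood of $\sigma^\circ$ in $U$. So an interior monomial extends by zero to a continuous piecewise polynomial on a complete fan.

A neat group $H$ acts freely on interior monomials. Hence, for such $H$, every cuspidal $f$ can be written as $f=\sum_{h\in H}hf_0$, with $f_0$ a finite linear combination of interior monomials. If $f$ has degree $s+kr$, take any such expression, with $H$ neat or not, and put
$$\{f\}_k=\frac{\langle f_0\rangle_k}{[\mathrm{GL}_r(\mathbb Z):H]}.$$

This is well defined. By Lemma 3, it is unchanged when we shrink $H$ and replace $f_0$ by its sum over coset representatives. So two expressions can be compared using a common neat $H$ and a common simplicial fan. The two functions $f_0$ then differ by a linear combination of terms $m-hm$ with $h\in H$, and $\langle\cdot\rangle_k$ kills these.

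Both identities of Lemma 3 carry over to $\{\cdot\}_k$. For the first, choose $H$ with $hHh^{-1}\subset\mathrm{GL}_r(\mathbb Z)$; the two groups have the same index.

For any periodic $f$ of degree $N$, the product $\det\cdot f$ is cuspidal. We can therefore define
$$j(f)=(-1)^r\,b^{-1}\{\det\cdot f\}_{k+1}.$$
Since $\det\cdot hf=(\det h)^2\,h(\det\cdot f)$, we obtain
$$j(hf)=|\det h|^{-w}j(f),\qquad\text{and}\qquad j(f)=\{f\}_k\ \text{ if $f$ is cuspidal.}\tag{3}$$

### 4.3. The perfect cone function

By Voronoi's theory [S, Ch. 3], $R$ is a locally finite polyhedron whose vertices are the perfect forms of minimum $1$. Its normal fan is the perfect cone fan on $C^*$, whose cones are spanned by matrices $vv^t$. The function
$$\psi(x)=\min_{T\in R}\langle T,x\rangle$$
is linear on these cones, and $\psi(vv^t)=1$ for primitive $v$.

**Proposition 4.** *$j(\psi^N)=(-1)^{N-r}\,2^NN!\,b^{-1}M_r(k)$.*

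*Proof.* Take a neat principal congruence subgroup $H$ so small that no perfect cone has two $H$-equivalent rays. Order the $H$-orbits of rays. The resulting pulling triangulation $\Sigma'$ is an $H$-invariant simplicial refinement with no new rays.

On $C^*$ we have $x=\sum_{\pm v}x_v(x)\,vv^t$, where $x_v$ is the piecewise linear function of the ray $vv^t$ in $\Sigma'$. The Cauchy–Binet formula gives
$$\det x=\sum_V(\det V)^2\,x_V,\qquad x_V=x_{v_1}\cdots x_{v_r}.\tag{4}$$
The sum runs over the frames for which $\sigma_V=\sum_i\mathbb R_{\ge0}v_iv_i^t$ belongs to $\Sigma'$. Each $x_V$ is an interior monomial. We claim that
$$\langle x_V\psi^N\rangle_{k+1}=|\det V|^{-w-2}\,(-2)^NN!\int_{K_V}(\det S)^{k+1}\prod_{i<j}dS_{ij}.\tag{5}$$

Apply $V^{-1}$ to the function and the fan. By Lemma 3, this accounts for the factor $|\det V|^{-w-2}$. The cone $\sigma_V$ becomes the cone of nonnegative diagonal matrices. Its star projects to a complete fan on the quotient of $U$ by the diagonal matrices. This quotient has dimension $p=s-r$.

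Let $\tau\supset\sigma_V$ be a maximal cone, with image $\bar\tau$. Take defining forms $l_1,\dots,l_s$ of $\tau$ with $l_i=x_{v_i}|_\tau$ for $i\le r$. The remaining forms vanish on diagonal matrices and define $\bar\tau$. Hence $x_V|_\tau\,e_\tau=e_{\bar\tau}$.

On $\tau$, the transformed function $\psi$ equals $\langle S_\tau,\cdot\rangle$ for a vertex $S_\tau$ of $V^tRV$. Since $\tau\supset\sigma_V$, this vertex lies in $K_V$. It minimizes every $x\in\tau$ on $K_V$. So (B2) applies to $K_V$ in the affine space $\{S_{ii}=1\}$, whose lattice measure is $2^p\prod_{i<j}dS_{ij}$. Taking the homogeneous part of degree $N-p=r(k+1)$ gives
$$\beta\big(V^{-1}(x_V\psi^N)\big)=\frac{(-2)^pN!}{(N-p)!}\int_{K_V}\langle S,x\rangle^{N-p}\prod_{i<j}dS_{ij}.$$
Now (5) follows from $\Omega^{k+1}\langle S,x\rangle^{N-p}=(N-p)!\,\det(2S)^{k+1}$.

Only frames with $\dim K_V=p$ contribute. Every such frame occurs in (4). Indeed, the normal cone of the corresponding face of $R$ has dimension $r$ and is generated by rank one matrices in the span of the $v_iv_i^t$. It therefore equals $\sigma_V$, which is simplicial and so is not subdivided in $\Sigma'$.

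Finally, the $\mathrm{GL}_r(\mathbb Z)$-orbit of $V$ splits into $[\mathrm{GL}_r(\mathbb Z):H]/|\mathrm{Aut}\,V|$ orbits of $H$. So (4) and (5) give $\{\det\cdot\psi^N\}_{k+1}=(-2)^NN!\,M_r(k)$. ∎

## 5. Proof of Theorem B

Take $G=\mathrm{Sp}_{2g}(\mathbb Q)$ and $\Gamma_0=\mathrm{Sp}_{2g}(\mathbb Z)$, with $g=k+r\ge2$. Let $F$ be the standard boundary component of genus $k$.

The group $Q=Q_F(\mathbb Q)$ is the stabilizer of an isotropic subspace of dimension $r$. Let $h:Q\to\mathrm{GL}_r(\mathbb Q)$ be its action on that subspace. Then $U_F(\mathbb R)=U$ and $C_F^*=C^*$, and $Q$ acts on them through $h$.

Define two functionals on $\mathcal P^N$:
$$\Lambda(f)=\deg\big(L^{t_k}\cap I(f)\big),\qquad J(f)=j(\bar f|_{C^*}).$$
The functional $\Lambda$ is $G$-invariant, because conjugation preserves both the class $L$ and the index of the level group.

**Lemma 5.** *$J$ is $G$-invariant.*

*Proof.* Let $f$ be $\Gamma$-invariant. For $a\in G$ put $\varphi(a)=j((af)|_{C^*})$. By (3),
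$$\varphi(qa\gamma)=|\det h(q)|^{-w}\varphi(a)\qquad(q\in Q,\ \gamma\in\Gamma).$$

Every arithmetic subgroup $A\subset Q$ is a lattice in the unimodular group $\{q\in Q_F(\mathbb R):|\det h(q)|=1\}$. Let $\mu(A)$ be its covolume, normalized so that $\mu(\Gamma_{0,F})=1$. Conjugation by $q$ has determinant $\det h(q)^{r+1}$ on $U_F$ and $\det h(q)^{2k}$ on $W_F/U_F$, and it preserves volume on the Levi quotient. Hence
$$\mu(qAq^{-1})=|\det h(q)|^{w}\mu(A).$$
Thus $\varphi(a)\,\mu(Q\cap a\Gamma a^{-1})$ depends only on the double coset $Qa\Gamma$.

We have $G=Q\Gamma_0$, since $\Gamma_0$ is transitive on rational isotropic subspaces of dimension $r$. The fibre of $\Gamma_0/\Gamma\to Q\backslash G/\Gamma$ through $a$ is a $\Gamma_{0,F}$-orbit of size $\mu(Q\cap a\Gamma a^{-1})$. Therefore
$$J(f)=\frac1{[\Gamma_0:\Gamma]}\sum_{a\in Q\backslash G/\Gamma}\varphi(a)\,\mu(Q\cap a\Gamma a^{-1}).$$
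Given $c\in G$, shrink $\Gamma$ so that $c\Gamma c^{-1}\subset\Gamma_0$. Replacing $(f,\Gamma)$ by $(cf,c\Gamma c^{-1})$ only reindexes this sum by $a\mapsto ac$. ∎

**Lemma 6.** *$\Lambda=a_0^{(k)}J$ on $\mathcal P^N_{t_k}$.*

*Proof.* Both sides are $\Gamma_0$-invariant and vanish on $\mathcal P^N_{t_k-1}$. By the congruence subgroup property, we may therefore assume that $f$ is elementary of type $F$ on a good model with $\Gamma=\Gamma(\ell)$ and $\ell\ge3$. Let $m$ be its monomial and $\sigma$ its cone.

The map $h:\Gamma_{0,F}\to\mathrm{GL}_r(\mathbb Z)$ is surjective, with kernel $W_F(\mathbb Z)\rtimes\mathrm{Sp}_{2k}(\mathbb Z)$. The group $\Gamma^F$ has index
$$\nu=\ell^{s+2kr}\,|\mathrm{Sp}_{2k}(\mathbb Z/\ell)|$$
in this kernel. Formula (2) thus becomes
$$\bar f|_{C^*}=\frac{\nu}{[\Gamma_0:\Gamma]}\sum_{h\in\mathrm{GL}_r(\mathbb Z)}hm,$$
where $m$ is now restricted to $C^*$. By (3),
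$$J(f)=\frac{\nu}{[\Gamma_0:\Gamma]}\langle m\rangle_k.\tag{6}$$

To compute $\Lambda(f)$, recall the boundary charts [FC, Ch. IV]. At level one, the chart over an abelian variety $B\in\mathcal A_k$ is a torus embedding of a torsor over $B^r$ with cocharacter lattice $\mathrm{Sym}_r(\mathbb Z)$. Functions of weight $T$ on the torsor are sections of a line bundle $\mathcal L_T$, whose class is $2T$ tensored with the principal polarization. In particular,
$$\int_{B^r}c_1(\mathcal L_T)^{kr}=(kr)!\,\det(2T)^k=\Omega^k\langle T,x\rangle^{kr}.$$
The boundary divisor attached to the linear function $\langle T,\cdot\rangle$ has class $-c_1(\mathcal L_T)$. Powers of linear forms span the polynomials of degree $kr$. So the class on $B^r$ attached to any such polynomial $P$ has degree $(-1)^{kr}\Omega^kP$.

At level $\ell$, the variety $B^r$ is replaced by an isogenous cover of degree $\ell^{2kr}$. The lattice is replaced by $\ell\,\mathrm{Sym}_r(\mathbb Z)$, which multiplies each $e_\tau$ by $\ell^s$.

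The fibre of $Z_\sigma$ over a point of $\mathcal A_k(\ell)$ is the toric bundle over this cover determined by the star of $\sigma$ in $C^*$. The $D_\rho$ with $\rho\subset\sigma$ restrict to the corresponding toric normal bundles. Complete the star to a smooth complete fan in $U$. The degree of $[f]$ on the fibre then equals the degree of the class of $m$ on the resulting complete toric bundle. By (B1), this is $\ell^{s+2kr}\langle m\rangle_k$.

Finally, $L^{t_k}$ has degree $|\mathrm{Sp}_{2k}(\mathbb Z/\ell)|\,a_0^{(k)}$ on the Satake closure of $\mathcal A_k(\ell)$. Hence
$$\Lambda(f)=\frac{\nu}{[\Gamma_0:\Gamma]}\,a_0^{(k)}\langle m\rangle_k.$$
Comparing with (6) proves the lemma. ∎

**Theorem 7.** *For $N=t_g-t_k$ and every $f\in\mathcal P^N$, we have $\Lambda(f)=a_0^{(k)}\,j(\bar f|_{C^*})$.*

*Proof.* By Lemma 5, the functional $\Lambda-a_0^{(k)}J$ is $G$-invariant, so it kills $\mathcal R$. By Lemma 6, it kills $\mathcal P^N_{t_k}$. By Lemma 2, it is zero. ∎

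*Proof of Theorem B.* The divisor $D$ corresponds to the $\Gamma_0$-invariant function $\psi_g$ that is linear on perfect cones and equals $1$ on $vv^t$ for primitive $v$. Thus $a_N^{(g)}=\Lambda(\psi_g^N)$. The perfect cone fan in rank $g$ restricts to the perfect cone fan in rank $r$, so $\psi_g|_{C^*}=\psi$. Apply Theorem 7 and Proposition 4. ∎

## 6. Hodge classes and examples

Let $\lambda_i$ be the Chern classes of the Hodge bundle.

**Corollary 8.** *Let $P(\lambda)$ be a polynomial of weighted degree $t_g-N$. Then $\int_{\mathcal A_g^{\rm Perf}} P(\lambda)D^N=0$ unless $t_g-N=t_k$ for some $k$. In that case*
$$\int_{\mathcal A_g^{\rm Perf}}P(\lambda)\,D^N=\frac{a_N^{(g)}}{a_0^{(k)}}\int_{\overline{\mathcal A}_k}P(\lambda).$$

The last integral is given by Hirzebruch–Mumford proportionality.

*Proof.* Work on a good model $X$ of level $\ell$. By Goresky and Pardon [GP], the $\lambda_i$ are pulled back from the complex cohomology of the level $\ell$ Satake compactification. By Theorem A, $D^N$ pushes forward there to a combination of the closures $Y_i$ of the strata of dimension $t_g-N$. This gives the vanishing.

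For the formula, it suffices to show that the lift of $P(\lambda)$ has degree $\int_{\overline{\mathcal A}_k(\ell)}P(\lambda)$ on each $Y_i$. The proportionality constant is then found by taking $P=\lambda_1^{t_k}$.

Consider the rational map $\overline{\mathcal A}_k(\ell)\times\overline{\mathcal A}_1(\ell)\dashrightarrow X$ given by $(B,E)\mapsto B\times E^{g-k}$, and resolve it by a normal modification. For a suitable choice of level structure, the strict transform of $\overline{\mathcal A}_k(\ell)\times\{\infty\}$ maps birationally onto $Y_i$. Semiabelian extensions over a normal base are unique [FC, I.2.7]. So on this strict transform the Hodge bundle is the sum of the genus $k$ Hodge bundle and a trivial bundle. The claim follows from the projection formula. ∎

**Torus rank at most four.** For $S=V^tTV\in K_V$ we have $(\det V)^2=\det S/\det T$. Hadamard's inequality gives $\det S\le1$. Hermite's constants give $1/\det T\le 1,\frac43,2,4$ for $r=1,2,3,4$. So for $r\le4$ either $|\det V|=1$, or $r=4$ and $K_V$ is a point.

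Hence only the standard frame contributes, and it has $2^rr!$ automorphisms. By Minkowski reduction, its polytope is cut out by the inequalities $S[v]\ge1$ for nonzero $v\in\{0,\pm1\}^r$.

For $r=1$ we recover $a_g^{(g)}=\frac12(-2)^{g-1}(g-1)!\,a_0^{(g-1)}$, as in [EGH2]. For $r=2$, the sum of three terms in [EGH2] becomes
$$a_{2g-1}^{(g)}=-2^{2g-4}(2g-3)!\;a_0^{(g-2)}\int_{-1/2}^{1/2}(1-x^2)^{g-1}dx.$$
For $g=2,3,4$ this gives $-\frac{11}{12}$, $-\frac{203}{240}$ and $-\frac{1759}{3360}$.

For $r=3$, the first case beyond [EGH2], we obtain
$$a_{3g-3}^{(g)}=\frac{(-1)^g\,2^{3g-3}\,(3g-3)!\;a_0^{(g-3)}}{48\,(2g-4)(2g-3)(2g-2)}\int_K(1-x^2-y^2-z^2+2xyz)^{g-2}\,dx\,dy\,dz.$$
Here $K$ is Soulé's truncated cube. It is obtained from $[-\frac12,\frac12]^3$ by removing the corner $x+y+z<-1$ and its three images under changes of two signs. Direct integration gives the following values.

| $g$ | integral over $K$ | $a^{(g)}_{3g-3}$ |
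|---|---|---|
| 3 | $4103/5760$ | $-4103/144$ |
| 4 | $1636249/2903040$ | $1636249/2160$ |
| 5 | $386336837/851558400$ | $-386336837/20160$ |

The values for $g\le4$ agree with [vdG] and [EGH1], where they were obtained by different methods. The numbers in [EGH1] are computed on the coarse space and are twice ours. The last row gives $L^3D^{12}$ on $\mathcal A_5^{\rm Perf}$, which is new.

## References

[A] A. Ash, *Small-dimensional classifying spaces for arithmetic subgroups of general linear groups*, Duke Math. J. 51 (1984).

[AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge, 2010.

[BFIM] Y. Bae, J. Feusi, A. Iribar López, S. Molcho, *Weight decomposition for toroidal abelian fibrations*, arXiv:2608.14337.

[B1] M. Brion, *Points entiers dans les polyèdres convexes*, Ann. Sci. École Norm. Sup. 21 (1988).

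[B2] M. Brion, *Piecewise polynomial functions, convex polytopes and enumerative geometry*, Banach Center Publ. 36 (1996); and *Equivariant Chow groups for torus actions*, Transform. Groups 2 (1997).

[EGH1] C. Erdenberger, S. Grushevsky, K. Hulek, *Intersection theory of toroidal compactifications of $\mathcal A_4$*, Bull. London Math. Soc. 38 (2006); arXiv:math/0503017.

[EGH2] C. Erdenberger, S. Grushevsky, K. Hulek, *Some intersection numbers of divisors on toroidal compactifications of $\mathcal A_g$*, J. Algebraic Geom. 19 (2010); arXiv:0707.1274.

[FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.

[Gå] L. Gårding, *Extension of a formula by Cayley to symmetric determinants*, Proc. Edinburgh Math. Soc. 8 (1948).

[GP] M. Goresky, W. Pardon, *Chern classes of automorphic vector bundles*, Invent. Math. 147 (2002).

[J] S. Johnston, *Punctured log Gromov–Witten theory of log modifications and double ramification cycles with target log variety*, arXiv preprint, September 2026.

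[M] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).

[S] A. Schürmann, *Computational geometry of positive definite quadratic forms*, AMS, 2009.

[SB] N. Shepherd-Barron, *Perfect forms and the moduli space of abelian varieties*, Invent. Math. 163 (2006).

[vdG] G. van der Geer, *The Chow ring of the moduli space of abelian threefolds*, J. Algebraic Geom. 7 (1998).
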